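\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Automorphisms with the same Julia set]{Polynomial automorphisms of $\mathbb{C}^2$\\ with the same Julia set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem*{ex}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\sub}{\subseteq}
\newcommand{\co}{\colon}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
We prove that two loxodromic polynomial automorphisms $f$ and $g$ of $\C^2$ have the same Julia set if and only if $f^n=g^m$ for some non-zero integers $n$ and $m$. No hyperbolicity is assumed. The same relation holds as soon as the measures of maximal entropy of $f$ and $g$ are not mutually singular. Moreover, every biholomorphic map of $\C^2$ that takes the Julia set of $f$ onto that of $g$ is polynomial and conjugates an iterate of $f$ to an iterate of $g$ or $g^{-1}$. We close with examples that show the limits of these statements.
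\end{abstract}

\maketitle

\section{Introduction}
\noindent A \emph{H\'enon map} is an automorphism of $\C^2$ of the form
$$
(z,w)\mapsto (p(z)-\delta w,\,z),
$$
where $\delta\neq0$ and $p$ is a monic polynomial of degree at least 2. A polynomial automorphism of $\C^2$ is called \emph{loxodromic} if it is polynomially conjugate to a composition of H\'enon maps. By~\cite{FM}, all other polynomial automorphisms are conjugate to triangular maps, whose dynamics is elementary.

Let $f$ be loxodromic, and let $\K^+(f)$ and $\K^-(f)$ be the sets of points with bounded forward and backward orbits, respectively. Their boundaries are denoted by $\J^+(f)$ and $\J^-(f)$. The compact sets
$$
\J(f)=\J^+(f)\cap\J^-(f),\qquad \K(f)=\K^+(f)\cap\K^-(f)
$$
are the \emph{Julia set} and the \emph{filled Julia set} of $f$. The map $f$ has a unique measure of maximal entropy $\mu_f$, and its support $\J^*(f)$ is contained in $\J(f)$; see~\cite{BLS}. S.~Lamy proved in~\cite[Th\'eor\`eme~5.4]{La} that the unbounded set $\J^+(f)$ essentially determines $f$; see~\cite{Vi} for this question in higher dimensions.

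\begin{thm}[\cite{La}]\label{thm:lamy}
If $f$ and $g$ are loxodromic automorphisms of $\C^2$ with $\J^+(f)=\J^+(g)$, then $f^n=g^m$ for some non-zero integers $n,m$.
\end{thm}

Less is known about the compact invariants. Automorphisms with the same periodic points were treated by arithmetic methods in~\cite{DF,Ab}. Pairs with $\mu_f=\mu_g$ are the subject of a recent paper by R.~Dujardin~\cite{Du}, where the corresponding problem for Julia sets is described as open outside of special cases, notably the hyperbolic one. If $f$ and $g$ are compositions of H\'enon maps in the same coordinates, the problem for sets reduces to the problem for measures, because $\mu_f$ is then the pluripotential equilibrium measure of $\K(f)$~\cite{BS1}. In general no such coordinates exist. We solve the problem for all pairs.

\begin{thm}\label{thm:main1}
Two loxodromic automorphisms $f$ and $g$ of $\C^2$ satisfy $\J(f)=\J(g)$ if and only if $f^n=g^m$ for some non-zero integers $n,m$. The same is true with $\J^*$ or $\K$ in place of $\J$.
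\end{thm}

\noindent In fact, much weaker hypotheses suffice, and the two maps may be compared through a transcendental change of coordinates.

\begin{thm}\label{thm:main2}
Let $f$ and $g$ be loxodromic automorphisms, and let $\xi\co\C^2\to\C^2$ be biholomorphic. The following are equivalent.
\begin{enumerate}
\item $\xi(\J(f))=\J(g)$.
\item $\xi(\J^*(f))=\J^*(g)$.
\item $\xi^{-1}(\K(g))\cap U=\K(f)\cap U$ for some open set $U$ that meets $\J^*(f)$.
\item The measures $\xi^*\mu_g$ and $\mu_f$ are not mutually singular.
\item The map $\xi$ is polynomial and, for some non-zero integers $n,m$,
\begin{equation}\label{eq:main}
\xi\circ f^n=g^m\circ\xi.
\end{equation}
\end{enumerate}
\end{thm}

\noindent In particular, $\mu_f$ and $\mu_g$ are always either equal or mutually singular. If $\xi$ is assumed to conjugate $f$ to $g$, the fact that it is polynomial is due to S.~Cantat and R.~Dujardin~\cite{CD1}. We claim no priority for the case $\mu_f=\mu_g$, although our proof does not use~\cite{Du}.

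The strategy has a parallel in the work of M.~Bonk, M.~Lyubich, and S.~Merenkov~\cite{BLM}, and of S.~Merenkov and L.~Shen~\cite{MS}, on carpet Julia sets. There, a map between two Julia sets is examined at small scales, the \emph{conformal elevator} brings these scales to a definite size, and a rigidity statement at that size yields a functional equation. An automorphism of $\C^2$ is conformal only along its stable and unstable manifolds. We therefore run two elevators, one forward and one backward, and stop them at the same scale. As in~\cite{LP,JX}, this is done at a point that is generic for an invariant measure. The limit is a product of two planar sets, and these sets turn out to be too irregular for the limit to be a product in any other way. So the measure class of $\mu_f$ remembers the stable and unstable directions.

Sections~\ref{sec:prelim} and~\ref{sec:pesin} collect what we need from pluripotential theory and Pesin theory. In Section~\ref{sec:slices} we show that slices of Julia sets are not flat. The elevator is set up in Section~\ref{sec:elevator}, and Section~\ref{sec:two} derives from it the key Proposition~\ref{prop:key}. Section~\ref{sec:MA} passes from sets to measures. Theorems~\ref{thm:main1} and~\ref{thm:main2} are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:examples} contains examples.

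\section{Green functions and related concepts}\label{sec:prelim}
\noindent For a locally bounded plurisubharmonic function $v$ on an open subset of $\C^2$, we write $\MA(v)=(dd^cv)^2$ for its Monge--Amp\`ere measure. We use three facts from~\cite{BT1}.
\begin{itemize}
\item \emph{Continuity.} If $v_k\to v$ uniformly, then $\MA(v_k)\to\MA(v)$ weakly.
\item \emph{Maximality.} Let $u,v$ be locally bounded and plurisubharmonic near the closure of a bounded open set $\Omega$, with $v$ continuous. If $\MA(v)=0$ in $\Omega$ and $u\le v$ on $\partial\Omega$, then $u\le v$ in $\Omega$.
\item \emph{Balayage.} If $B$ is an open ball whose closure lies in the domain of $v$, there is a plurisubharmonic $\widetilde v\ge v$ with $\widetilde v=v$ outside $B$ and $\MA(\widetilde v)=0$ in $B$.
\end{itemize}
Weak convergence of measures is always tested on continuous functions with compact support.

If $f$ is a composition of H\'enon maps and $d$ is its degree, the \emph{Green functions} of $f$ are
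$$
G^\pm=G_f^\pm=\lim_{n\to\infty}d^{-n}\log^+\|f^{\pm n}\|.
$$
For a general loxodromic $f$ we fix a conjugacy to such a composition and use it to define $d$ and $G^\pm$. The following properties can be found in~\cite{BS1,BLS,DS}. The functions $G^\pm$ are continuous, non-negative, and plurisubharmonic. They vanish exactly on $\K^\pm$, are pluriharmonic elsewhere, and satisfy $G^\pm\circ f^{\pm1}=d\cdot G^\pm$. For $G_f=G^++G^-$ and some $C\ge1$ we have
\begin{equation}\label{eq:growth}
C^{-1}\log^+\|x\|-C\le G_f(x)\le C\log^+\|x\|+C.
\end{equation}
The currents $T^\pm=dd^cG^\pm$ have supports $\J^\pm$, and $T^\pm\wedge T^\pm=0$, while $T^+\wedge T^-=\mu_f$. Hence
\begin{equation}\label{eq:MA}
\MA(G_f)=2\mu_f.
\end{equation}
The measure $\mu_f$ and the sets $\K,\J,\J^*$ do not change if $f$ is replaced by $f^n$, $n\in\Z\setminus\{0\}$. The inverse of a composition of H\'enon maps is linearly conjugate to another such composition. Thus every statement below has a counterpart for $f^{-1}$, with the signs $+$ and $-$ exchanged.

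The next result is used only to show that $\xi$ is polynomial.

\begin{thm}[\cite{FS,DS}]\label{thm:current}
Every positive closed $(1,1)$-current on $\C^2$ with support in $\K^+$ is a constant multiple of $T^+$.
\end{thm}

\noindent This is usually stated for currents on $\mathbb P^2$. The two forms are equivalent: in H\'enon coordinates the closure of $\K^+$ meets the line at infinity in one point, and positive closed $(1,1)$-currents extend across a point~\cite{Ha}.

\section{Pesin boxes and their local structure}\label{sec:pesin}
\noindent In Sections~\ref{sec:pesin}--\ref{sec:two}, $f$ is loxodromic and $\mu=\mu_f$. The following theorem summarizes results from~\cite{BS2} and~\cite[Sections~2--4]{BLS}.

\begin{thm}[\cite{BS2,BLS}]\label{thm:BLS}
The measure $\mu$ is ergodic, and its Lyapunov exponents satisfy $\chi^s<0<\chi^u$. Moreover, the following hold.

{\rm(a)} For all $x$ in an invariant set of full measure, the unstable manifold $W^u(x)$ is a dense subset of $\J^-$, and it is the image of an injective holomorphic immersion $\psi^u_x\co\C\to\C^2$ with $\psi_x^u(0)=x$ and $\|(\psi^u_x)'(0)\|=1$, which can be chosen measurably in $x$. Likewise, the stable manifold $W^s(x)=\psi^s_x(\C)$ is a dense subset of $\J^+$.

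{\rm(b)} Almost every point lies in one of countably many compact sets $P$ of positive measure, called \emph{Pesin boxes}, of the following kind. There is a holomorphic chart onto $\D^2$ in which $P\sub(\frac12\D)^2$. Through each $x\in P$ pass a local unstable manifold $D^u(x)$ and a local stable manifold $D^s(x)$. They are graphs of holomorphic functions $\D\to\D$ over the first and the second coordinate, respectively, and depend continuously on $x$. Two disks of the same type are equal or disjoint. Two disks of different types meet transversally in a single point, which lies in $P$.

{\rm(c)} Let
$$
m^u_x=dd^c(G^+\circ\psi^u_x),\qquad m^s_x=dd^c(G^-\circ\psi^s_x).
$$
For almost every $x\in P$, let $X^u,X^s\sub\C$ be the compact sets that correspond to $P\cap D^u(x)$ and $P\cap D^s(x)$ under $\psi_x^u$ and $\psi^s_x$. Then
$$
\Phi_x(\zeta,\eta)=D^s(\psi^u_x(\zeta))\cap D^u(\psi^s_x(\eta))
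$$
is a homeomorphism of $X^u\times X^s$ onto $P$ that sends $m^u_x|_{X^u}\otimes m^s_x|_{X^s}$ to a positive multiple of $\mu|_P$.
\end{thm}

We call the points in (a) \emph{regular}. We write $e^u_x=(\psi^u_x)'(0)$ and $E^u(x)=\C e^u_x$, and similarly for $s$. The measures $m^u_x,m^s_x$ have no atoms, since their potentials are continuous.

Let $e_1,e_2$ be a basis of $\C^2$. We say that a finite measure $\nu$ on $\C^2$ is a \emph{product at $x$ along the lines $\C e_1,\C e_2$} if $\nu=\Phi_*(m_1\otimes m_2)$, where $m_1,m_2$ are finite measures on compact sets $X_1,X_2\sub\C$ that contain $0$, and $\Phi\co X_1\times X_2\to\C^2$ is a continuous injective map with
\begin{equation}\label{eq:linear}
\Phi(\zeta,\eta)=x+\zeta e_1+\eta e_2+o(|\zeta|+|\eta|),\qquad \Phi(0,0)=x.
\end{equation}
This property is preserved by biholomorphic maps of $\C^2$, the two lines being moved by the derivative.

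\begin{lem}\label{lem:product}
If $P$ is a Pesin box, then for almost every $x\in P$ the measure $\mu|_P$ is a product at $x$ along $E^u(x),E^s(x)$, with $\Phi=\Phi_x$.
\end{lem}

\begin{proof}
Only~\eqref{eq:linear} has to be checked. As $(\zeta,\eta)\to0$, the point $y=\Phi_x(\zeta,\eta)$ tends to $x$, and the disks through $y$ tend to those through $x$, locally in the $C^1$ sense. The vectors $y-\psi^u_x(\zeta)$ and $y-\psi^s_x(\eta)$ are short chords of $D^s(y)$ and $D^u(y)$. So they have the form $ae^s_x+o(|a|)$ and $be^u_x+o(|b|)$, with $a,b\in\C$. Therefore
$$
\zeta e^u_x+ae^s_x=be^u_x+\eta e^s_x+o(|\zeta|+|\eta|+|a|+|b|).
$$
It follows that $|a-\eta|+|b-\zeta|=o(|\zeta|+|\eta|)$, which gives~\eqref{eq:linear}.
\end{proof}

The local part of the next lemma is a form of~\cite[Lemma~6.4]{BLS}.

\begin{lem}\label{lem:tangent}
Let $P$ be a Pesin box and let $W$ be the image of an injective holomorphic immersion $\psi\co\C\to\C^2$. Suppose that $Z\sub P\cap W$ is an uncountable set of regular points such that $W$ is tangent to $E^u(x)$ at each $x\in Z$. Then $W=W^u(x)$ for some $x\in Z$.
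\end{lem}

\begin{proof}
The uncountable set $\psi^{-1}(Z)$ contains one of its accumulation points. So there are points $x_j\ne x$ in $Z$ that converge along $W$ to a point $x\in Z$. In the chart of $P$, let $z_j,z_*$ be the first coordinates of $x_j,x$, and let $D^u(x_j),D^u(x)$ be the graphs of $\gamma+h_j,\gamma$, respectively. A neighborhood of $x$ in $W$ is the graph of $\gamma+h$, where $h$ is holomorphic near $z_*$ and $h(z_*)=0$. The tangency at $x_j$ means that
$$
h(z_j)=h_j(z_j),\qquad h'(z_j)=h_j'(z_j).
$$

Suppose that $h\not\equiv0$. For large $j$ we then have $h(z_j)\neq0$, so $D^u(x_j)$ is disjoint from $D^u(x)$. Thus $\log(2/|h_j|)$ is a positive harmonic function on $\D$. Harnack's gradient estimate at $z_j\in\frac12\D$ gives
$$
\left|\frac{h'(z_j)}{h(z_j)}\right|\le C\log\frac{2}{|h(z_j)|}
$$
with an absolute constant $C$. The left side is comparable to $1/|z_j-z_*|$ and the right side to $\log(1/|z_j-z_*|)$, a contradiction. Hence $W$ and $W^u(x)$ have the same germ at $x$.

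Consider the set of pairs $(\zeta,\zeta')$ such that the germs of $\psi$ at $\zeta$ and of $\psi^u_x$ at $\zeta'$ parametrize the same germ of a curve. It is the graph of a conformal map between non-empty open subsets of $\C$. By the identity theorem this graph is closed in $\C\times\C$. Gluing two copies of $\C$ along it, we therefore get a connected Hausdorff Riemann surface $\Sigma$. This surface is not compact, because $\psi$ and $\psi^u_x$ define a non-constant holomorphic map $\Sigma\to\C^2$. It is not hyperbolic, because it contains a copy of $\C$. So $\Sigma$ is isomorphic to $\C$ or $\C\setminus\{0\}$. Since injective entire functions are onto $\C$, each of the two copies is all of $\Sigma$. This means that $W=W^u(x)$.
\end{proof}

\section{Slices of Julia sets}\label{sec:slices}
\noindent Let $\psi\co\C\to\K^-$ be a non-constant holomorphic map and $u=G^+\circ\psi$. We call the measure $dd^cu$ a \emph{slice} if there are $N>0$ and $R_k\to\infty$ with
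\begin{equation}\label{eq:order}
\max_{|\zeta|\le R_k}u(\zeta)\le R_k^N.
\end{equation}
The measures obtained in this way from $f^{-1}$ are also called slices. A subset of $\C$ is \emph{flat} if it is a convex subset of a real line or a union of parallel real lines.

\begin{prop}\label{prop:slice}
The support of a slice is non-empty, is nowhere dense, has no isolated points, and is not flat.
\end{prop}

Statements of this kind are known. By~\cite{BK} the set $\J^+$ is never smooth, and by~\cite{CD2} its complex slices are never rectifiable curves. We give a direct proof of the version that we need, starting with a model case.

\begin{lem}\label{lem:model}
There is no holomorphic map $\psi\co\C\to\K^-$ such that $G^+(\psi(\zeta))\le|\im\zeta|$ for all $\zeta$, with equality when $\im\zeta\ge0$.
\end{lem}

\begin{proof}
It is enough to show that every such $\psi$ has period $2\pi$. Indeed, the maps $f^n(\psi(\zeta/d^n))$ satisfy the same hypothesis. So $\psi$ would have period $2\pi/d^n$ for all $n\in\N$ and would be constant, which it is not.

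We may assume that $f$ is a composition of H\'enon maps. List their polynomials $p_j$, of degrees $d_j$, and their constants $\delta_j$ in the order of application, and repeat the list periodically for $j\ge0$. To a point $(z_0,z_{-1})\in\C^2$ we associate the sequence
$$
z_{j+1}=p_j(z_j)-\delta_jz_{j-1},\qquad j\ge0.
$$
Put $N_0=1$ and $N_{j+1}=d_jN_j$. Let $R$ be large and
$$
V=\{(z,w)\co|z|>\max(|w|,R)\}.
$$
All terms $O(1/R)$ below are uniform in $j$ and in the point. If $(z_0,z_{-1})\in V$, then by induction all $(z_j,z_{j-1})$ lie in $V$, and $z_{j+1}=z_j^{d_j}(1+\epsilon_j)$ with $\epsilon_j=O(1/R)$. The B\"ottcher function $\varphi=z_0\prod_{j\ge0}(1+\epsilon_j)^{1/N_{j+1}}$ of~\cite{HO} is thus holomorphic on $V$, and
\begin{equation}\label{eq:bottcher}
z_j=\varphi^{N_j}\bigl(1+O(1/R)\bigr)\quad\text{for } j\ge0,\qquad \log|\varphi|=G^+.
\end{equation}
Points with $|w|\ge|z|$ and $|w|>R$ escape under $f^{-1}$. So $\K^-$ lies in the union of $V$ and the closed bidisk of radius $R$. Consequently, on $\K^-$ we have
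\begin{equation}\label{eq:size}
|z_{-1}|\le Ce^{G^+},\qquad |z_j|\le C_je^{N_jG^+}\quad\text{for }j\ge0.
\end{equation}

Now let $(z_0,z_{-1})=\psi(\zeta)$, so that each $z_j$ is an entire function, and put $\Delta_j(\zeta)=z_j(\zeta+2\pi)-z_j(\zeta)$. For large $s>0$ the half-plane $H=\{\im\zeta>s\}$ is mapped by $\psi$ into $V$. On $H$ we have $|\varphi\circ\psi|=e^{\im\zeta}$, so $\varphi\circ\psi$ is a constant multiple of $e^{-i\zeta}$ and has period $2\pi$. By~\eqref{eq:bottcher},
\begin{equation}\label{eq:ratio}
\Delta_j/z_j=O(1/R)\quad\text{on } H,\quad j\ge0.
\end{equation}
For $j\ge 0$ we also have
\begin{equation}\label{eq:recursion}
\Delta_{j+1}=q_j\Delta_j-\delta_j\Delta_{j-1},\qquad q_j=\int_0^1p_j'(z_j+t\Delta_j)\,dt.
\end{equation}
On $H$, Equation~\eqref{eq:ratio} gives $q_j=d_jz_j^{d_j-1}(1+O(1/R))$. Since $d_j\ge2$ and $|z_j|>R$, for $R$ large enough this yields
\begin{equation}\label{eq:q}
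|q_j|-|\delta_j|-1\ge\tfrac32\,|z_{j+1}/z_j|>1.
\end{equation}

Suppose that $|\Delta_j|>|\Delta_{j-1}|$ at a point of $H$, for some $j\ge0$. Then~\eqref{eq:recursion} and~\eqref{eq:q} give $|\Delta_{j+1}|>|\Delta_j|$ and $|\Delta_{j+1}/z_{j+1}|\ge\frac32|\Delta_j/z_j|$ at this point. By induction $|\Delta_k/z_k|\to\infty$, contrary to~\eqref{eq:ratio}. Hence $|\Delta_j|$ is non-increasing in $j$ on $H$. Now~\eqref{eq:recursion} gives $(|q_j|-1)|\Delta_j|\le|\delta_j\Delta_{j-1}|$, and so
$$
|\Delta_j|\le|\delta_j|\,|z_j/z_{j+1}|\,|\Delta_{j-1}|.
$$
Multiplying these inequalities and using~\eqref{eq:bottcher} and~\eqref{eq:size}, we obtain
$$
|\Delta_j|\le|\delta_0\cdots\delta_j|\,|z_0/z_{j+1}|\,|\Delta_{-1}|\le C_j'\,e^{(2-N_{j+1})\im\zeta}\quad\text{on }H.
$$

Let $j\ge2$, so that $N_{j+1}-2>N_j$. The entire function $\Delta_j(\zeta)e^{-iN_j\zeta}$ is then bounded on $H$ and tends to $0$ as $\im\zeta\to+\infty$. It is bounded on $\C\setminus H$ by~\eqref{eq:size} and the inequality $G^+\circ\psi\le|\im\zeta|$. By Liouville's theorem it vanishes. Thus $\Delta_2=\Delta_3=0$. Since $\delta_j\neq0$, Equation~\eqref{eq:recursion} gives $\Delta_1=\Delta_0=\Delta_{-1}=0$, and so $\psi$ has period $2\pi$.
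\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slice}]
By symmetry we may assume that the slice is $dd^cu$ with $u=G^+\circ\psi$. Let $A$ be its support. The function $u$ is unbounded by~\eqref{eq:growth} and non-negative, so it is not harmonic and $A\neq\emptyset$. It is harmonic where it is positive and in the interior of its zero set. By the minimum principle it is not harmonic near any boundary point of the zero set. Hence $A=\partial\{u=0\}$, and $A$ is nowhere dense. An isolated point of $A$ would be an atom of $dd^cu$, which is impossible since $u$ is continuous.

Suppose that $A$ is a union of parallel lines, which we may take to be horizontal. The components of $\C\setminus A$ are strips and at most two half-planes. In each of them $u$ is non-negative and harmonic, with zero boundary values. In a strip $u$ vanishes, by~\eqref{eq:order} and the Phragm\'en--Lindel\"of principle. In a half-plane $u$ is a constant multiple of the distance to the boundary. At least one of these constants is positive. By an affine change of $\zeta$ we may assume that a half-plane with the largest constant is the upper half-plane, and that this constant is 1. This contradicts Lemma~\ref{lem:model}.

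If $A$ is flat in any other way, we may assume that $A=[0,\infty)$ or $A=[-1,1]$. Replace $\psi(\zeta)$ by $\psi(\zeta^2)$ or $\psi(\cos\zeta)$, respectively. The new function $u$ vanishes on $\R$ and is harmonic in both complementary half-planes. We get the same contradiction.
\end{proof}

\section{Conformal elevator}\label{sec:elevator}
\noindent For a measure $\nu$ on $\C$ or $\C^2$, a point $x$, and $r>0$, let $\nu_{x,r}$ be the measure $E\mapsto\nu(x+rE)$. A \emph{tangent measure} of $\nu$ at $x$ is a non-zero Radon measure that is a weak limit of $c_k\nu_{x,r_k}$, for some $c_k>0$ and $r_k\to0$; see~\cite[Chapter~14]{Ma}. We say that a set $S\sub\C^2$ \emph{splits along} two distinct complex lines $F_1,F_2$ through $0$ if $S=S_1+S_2$ with $S_1\sub F_1$ and $S_2\sub F_2$.

\begin{lem}\label{lem:blowup}
Let $\nu=\Phi_*(m_1\otimes m_2)$ be a product at $x$ along $\C e_1,\C e_2$, and identify $(\zeta,\eta)$ with $\zeta e_1+\eta e_2$. If $r_k\to0$, then $c_k\nu_{x,r_k}$ converges to a Radon measure $\tau$ if and only if $c_k(m_1\otimes m_2)_{0,r_k}$ does. In this case $\supp\tau$ splits along $\C e_1,\C e_2$.
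\end{lem}

\begin{proof}
The first measure is the image of the second under the map $\Phi_k(y)=(\Phi(r_ky)-x)/r_k$. By~\eqref{eq:linear} and the continuity of $\Phi^{-1}$, both $\Phi_k$ and $\Phi_k^{-1}$ tend to the identity, uniformly on bounded subsets of their domains. So if one of the two sequences has locally bounded mass, then so does the other, and their difference tends weakly to $0$. This proves the first assertion.

As a limit of product measures, $\tau$ satisfies
$$
\tau(\phi_1\otimes\theta_1)\,\tau(\phi_2\otimes\theta_2)=\tau(\phi_1\otimes\theta_2)\,\tau(\phi_2\otimes\theta_1)
$$
for all test functions $\phi_i,\theta_i$ on $\C$. Taking bump functions, we see that if $(\zeta_1,\eta_1)$ and $(\zeta_2,\eta_2)$ lie in $\supp\tau$, then so does $(\zeta_1,\eta_2)$.
\end{proof}

The next proposition is our substitute for the elevator of~\cite[Section~4]{BLM} and~\cite[Section~4]{MS}. Compactness comes here from Lusin's theorem rather than from Montel's.

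\begin{prop}\label{prop:elevator}
Let $P$ be a Pesin box. For almost every $x\in P$ there are slices $\alpha$ and $\beta$ such that $\alpha\otimes\beta$, written in the basis $e^u_x,e^s_x$, is a tangent measure of $\mu|_P$ at $x$.
\end{prop}

\begin{proof}
For a regular point $x$ let $u_x=G^+\circ\psi^u_x$ and $v_x=G^-\circ\psi^s_x$. For $n\in\Z$ the map $f^n$ sends $W^u(x)$ conformally onto $W^u(f^n(x))$. In our parametrizations it is therefore a linear map $\zeta\mapsto\lambda_n\zeta$, where $\lambda_n=\lambda_n(x)$ satisfies $|\lambda_n|=\|Df^n(x)e^u_x\|$. Thus
\begin{equation}\label{eq:scaling}
d^nu_x(\zeta)=u_{f^n(x)}(\lambda_n\zeta).
\end{equation}
Since $\K(f)$ is compact, there is $L>0$ with $\|Df^{\pm1}\|\le e^L$ on $\K(f)$. For almost every $x$, consecutive values of $\log|\lambda_n|$ differ by at most $L$, and $\log|\lambda_n|=n\chi^u+o(|n|)$ as $n\to\pm\infty$.

We first check that $u_x$ satisfies~\eqref{eq:order} for almost every $x$. Let $R_k=1/|\lambda_{-k}|=e^{k\chi^u+o(k)}$. By~\eqref{eq:scaling},
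$$
\max_{|\zeta|\le R_k}u_x=d^k\max_{|\zeta|\le1}u_{f^{-k}(x)}.
$$
By Poincar\'e recurrence the last maximum is bounded along a subsequence, and~\eqref{eq:order} follows. The same argument applies to $v_x$.

Let $\chi=\min(\chi^u,-\chi^s)$. By Lusin's theorem there is a compact set $\Lambda$ of regular points, with $1-\mu(\Lambda)<\chi/(3L)$, such that $u_y$ and $v_y$ satisfy~\eqref{eq:order} for all $y\in\Lambda$ and depend continuously on $y\in\Lambda$ for locally uniform convergence.

Let $x$ be generic. For $s>0$ let $n(s)$ be the least $n\in\N$ with $\log|\lambda_n|\ge s$. Then
$$
1\le|\lambda_{n(s)}|e^{-s}\le e^L,\qquad n(s)=s/\chi^u+o(s),
$$
and $n(s)$ takes each of its values on an interval of length at most $L$. By Birkhoff's theorem, the set of $s\in(0,S]$ with $f^{n(s)}(x)\notin\Lambda$ has length at most
$$
L\cdot\#\{1\le n\le n(S)\co f^n(x)\notin\Lambda\}\le S/3+o(S).
$$
Define $n'(s)$ in the same way, using $f^{-1}$ and the stable manifolds. The same bound holds for the set of $s$ with $f^{-n'(s)}(x)\notin\Lambda$. Hence there are $s_k\to\infty$ such that, with $n_k=n(s_k)$ and $n'_k=n'(s_k)$, both $f^{n_k}(x)$ and $f^{-n_k'}(x)$ lie in $\Lambda$.

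Put $r_k=e^{-s_k}$. After passing to a subsequence, $f^{n_k}(x)\to y\in\Lambda$ and $\lambda_{n_k}r_k\to c\neq0$. By~\eqref{eq:scaling}, $d^{n_k}u_x(r_k\zeta)\to u_y(c\zeta)$ locally uniformly. We treat $v_x$ in the same way and apply $dd^c$. This gives
$$
d^{n_k}(m^u_x)_{0,r_k}\to\alpha,\qquad d^{n'_k}(m^s_x)_{0,r_k}\to\beta,
$$
where $\alpha$ and $\beta$ are slices.

Finally, apply the Besicovitch density theorem~\cite[Chapter~2]{Ma} on each stable and unstable manifold; the parametrizations of one manifold differ by affine maps, so they have the same density points. By Theorem~\ref{thm:BLS}(c) and Fubini's theorem, for almost every $x\in P$ the origin is a density point of $X^u$ for $m^u_x$, and of $X^s$ for $m^s_x$. The two limits above then do not change if $m^u_x$ and $m^s_x$ are restricted to $X^u$ and $X^s$. Lemmas~\ref{lem:product} and~\ref{lem:blowup} complete the proof.
\end{proof}

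\section{Uniqueness of the product structure}\label{sec:two}
\noindent The following elementary lemma is in the spirit of the Darmois--Skitovich theorem on independent linear forms. Sets that satisfy~\eqref{eq:convex} below were studied in~\cite{Pi,FGH}, and the binomial expansion in the proof is borrowed from that theory.

\begin{lem}\label{lem:two}
Let $A,B\sub\C$ be non-empty, closed, nowhere dense sets without isolated points. Suppose that $S=A\times B$ splits along a pair of lines $\{F_1,F_2\}$ other than the pair of coordinate axes. Then $A$ or $B$ is flat.
\end{lem}

\begin{proof}
Let $\Pi$ be the projection onto $F_2$ along $F_1$. The splitting gives
\begin{equation}\label{eq:bracket}
y+\Pi(y'-y)\in S\quad\text{for all }y,y'\in S.
\end{equation}

Suppose first that one of the two lines is a coordinate axis. By symmetry we may assume that $F_1=\C\times\{0\}$, so that $\Pi(\zeta,\eta)=(\kappa\eta,\eta)$ with $\kappa\neq0$. Taking $y=(a,b)$ and $y'=(a,b')$ in~\eqref{eq:bracket}, we see that $A$ is invariant under translation by $\kappa(b'-b)$ for all $b,b'\in B$. The translations that preserve $A$ thus form a closed non-discrete subgroup of $\C$. Such a subgroup contains a real line, so $A$ is a union of parallel lines.

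Now suppose that neither line is a coordinate axis. Then both $\Pi(1,0)$ and $(1,0)-\Pi(1,0)$ have non-zero first coordinates, say $t$ and $1-t$. Taking $y=(a,b)$ and $y'=(a',b)$ in~\eqref{eq:bracket}, we get
\begin{equation}\label{eq:convex}
(1-t)a+ta'\in A\quad\text{for all }a,a'\in A.
\end{equation}
If $0<t<1$, the closed set $A$ is convex. Having no interior, it lies in a line and is flat. So we may assume that $\sigma=|t|+|1-t|>1$.

We claim that each $a\in A$ is an endpoint of a non-degenerate segment contained in $A$. By~\eqref{eq:convex} and induction on $n$,
$$
\sum_{I\sub\{1,\dots,n\}}t^{|I|}(1-t)^{n-|I|}a_I\in A
$$
for any choice of points $a_I\in A$. Let $a'\in A$. Choose $a_I=a'$ for $l$ of the sets with $|I|=k$, and $a_I=a$ for all other sets. This shows that $A$ contains the arithmetic progression
\begin{equation}\label{eq:progression}
a+l\,t^k(1-t)^{n-k}(a'-a),\qquad l=0,1,\dots,\tbinom nk.
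\end{equation}
Let $M_n=\max_k\binom nk|t|^k|1-t|^{n-k}$. Then $\sigma^n/(n+1)\le M_n\le\sigma M_{n-1}$. For large $n$ the maximum is attained at some $k$ with $0<k<n$, and for this $k$ we have $\binom nk\ge n$. Let $a'\to a$ with $a'\neq a$, and let $n$ be the least integer with $M_n|a'-a|\ge1$. Then $n\to\infty$. The corresponding progression~\eqref{eq:progression} starts at $a$, has at least $n$ steps, and has total length between $1$ and $\sigma$. A subsequence of these progressions converges to a segment, which proves the claim.

If $I,I'\sub A$ are segments, then the parallelogram $(1-t)I+tI'$ lies in $A$, and so it is degenerate. For $I'=I$ this shows that $t$ is real. It then shows that all segments in $A$ are parallel. Finally, $(1-t)I+tI$ is the segment $I$ dilated by $\sigma$ about its midpoint, so $A$ contains the whole line through $I$. By the claim, $A$ is a union of parallel lines.
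\end{proof}

We can now prove the rigidity statement on which both main theorems rest.

\begin{prop}\label{prop:key}
Let $P$ be a Pesin box and $\nu=\mu|_P$. Let $\nu'$ be a finite Borel measure on $\C^2$, and let $\rho\nu$ be its absolutely continuous part with respect to $\nu$. Then the following holds for $\nu$-almost every $x$ with $\rho(x)>0$. If $\nu'$ is a product at $x$ along $F_1,F_2$, then
$$
\{F_1,F_2\}=\{E^u(x),E^s(x)\}.
$$
\end{prop}

\begin{proof}
By the differentiation theorem for Radon measures~\cite[Chapter~2]{Ma}, for $\nu$-almost every $x$ we have
$$
|\nu'-\rho(x)\nu|(B(x,r))=o\bigl(\nu(B(x,r))\bigr)\quad\text{as }r\to0.
$$
If in addition $\rho(x)>0$, every tangent measure of $\nu$ at $x$ is thus a tangent measure of $\nu'$ at $x$. This applies to the measure $\alpha\otimes\beta$ from Proposition~\ref{prop:elevator}. By Lemma~\ref{lem:blowup}, the set $\supp\alpha\times\supp\beta$ splits along $F_1,F_2$. By Proposition~\ref{prop:slice} and Lemma~\ref{lem:two}, these lines are the coordinate axes of the basis $e^u_x,e^s_x$.
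\end{proof}

\section{Automorphisms sharing a filled Julia set}\label{sec:MA}
\noindent In this section $f,g$, and $\xi$ are as in Theorem~\ref{thm:main2}. We put
$$
u=G_f,\qquad v=G_g\circ\xi,\qquad \K=\K(f),\qquad \K'=\xi^{-1}(\K(g)).
$$
The functions $u$ and $v$ are continuous, proper, non-negative, and plurisubharmonic, with zero sets $\K$ and $\K'$. By~\eqref{eq:MA} we have $\MA(u)=2\mu_f$ and $\MA(v)=2\xi^*\mu_g$. The first lemma reflects the fact that $\J^*$ is the Shilov boundary of the filled Julia set~\cite{BS2}.

\begin{lem}\label{lem:hull}
If $\xi(\J(f))=\J(g)$ or $\xi(\J^*(f))=\J^*(g)$, then $\K=\K'$.
\end{lem}

\begin{proof}
In both cases the support $Y=\xi^{-1}(\J^*(g))$ of $\MA(v)$ lies in $\K$. Let $C>0$ be an upper bound for $u$ on the compact set $\{v\le1\}$. Then $u\le Cv$ on $Y$ and on $\{v=1\}$, hence on the boundary of $\{v<1\}\setminus Y$. By maximality $u\le Cv$ on $\{v<1\}$, and so $\K'\sub\K$. The opposite inclusion follows by exchanging $u$ and $v$.
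\end{proof}

The next lemma is the comparison argument of N.~Levenberg~\cite{Le}; see also~\cite{BT2} for local properties of equilibrium measures.

\begin{lem}\label{lem:compare}
Let $0\le w_1\le w_2$ be plurisubharmonic functions on a ball, with $w_2$ continuous. If $\MA(w_1)$ is carried by $\{w_2=0\}$, then $\MA(w_1)\le\MA(w_2)$.
\end{lem}

\begin{proof}
The function $\max(w_1+\epsilon,w_2)$ equals $w_1+\epsilon$ on the open set $\{w_2<\epsilon\}$, so its Monge--Amp\`ere measure is at least $\MA(w_1)$. It tends to $w_2$ uniformly as $\epsilon\to0^+$.
\end{proof}

\begin{prop}\label{prop:ac}
If $U$ is open and $\K\cap U=\K'\cap U$, then on $U$ the measure $\mu_f$ is absolutely continuous with respect to $\xi^*\mu_g$.
\end{prop}

\begin{proof}
Let $B$ be an open ball with $\overline B\sub U$. For $t>0$ let $w_t$ be the largest plurisubharmonic function on $B$ with $w_t\le\min(u,tv)$. It exists because $\min(u,tv)$ is continuous, and it is non-negative.

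Let $B'$ be a ball whose closure lies in $B\setminus\K$. Both $\MA(u)$ and $\MA(tv)$ vanish on $B'$. By maximality, the balayage of $w_t$ in $B'$ is still at most $\min(u,tv)$, so it equals $w_t$. Thus $\MA(w_t)$ is carried by $\K\cap B$, where $u=v=0$. Lemma~\ref{lem:compare} gives
\begin{equation}\label{eq:twobounds}
\MA(w_t)\le2\mu_f,\qquad \MA(w_t)\le2t^2\,\xi^*\mu_g\qquad\text{on }B.
\end{equation}

For $\epsilon>0$, the function $v$ is positive on the compact set $\overline B\cap\{u\ge\epsilon\}$. For large $t$ we therefore have $u-\epsilon\le tv$ on $B$, and hence $u-\epsilon\le w_t\le u$. So $w_t\to u$ uniformly as $t\to\infty$. The measures $2\mu_f-\MA(w_t)$ are positive and tend weakly to $0$, so their mass on any compact set $E\sub B$ tends to $0$. If $\xi^*\mu_g(E)=0$, this mass equals $2\mu_f(E)$ for all $t$, by~\eqref{eq:twobounds}. Hence $\mu_f(E)=0$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main1} and~\ref{thm:main2}}\label{sec:proofs}

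\subsection{Proof of Theorem~\ref{thm:main2}}
Condition (5) implies (1) and (2), because $\J$ and $\J^*$ do not change under passing to non-zero iterates. By Lemma~\ref{lem:hull}, each of (1) and (2) implies (3) with $U=\C^2$. If (3) holds, then $\mu_f(U)>0$, and Proposition~\ref{prop:ac} gives (4). It remains to derive (5) from (4).

There are Pesin boxes $P$ for $f$ and $Q$ for $g$ such that $\nu=\mu_f|_P$ and $\nu'=\xi^*(\mu_g|_Q)$ are not mutually singular. Let $\rho$ be as in Proposition~\ref{prop:key}. The set $\{\rho>0\}$ has positive $\nu$-measure, and its $\nu'$-null subsets are $\nu$-null. So $\nu$-almost every point $x$ of this set has the following properties: $x\in P$ is regular for $f$, the point $\xi(x)\in Q$ is regular for $g$, and, by Lemma~\ref{lem:product}, $\nu'$ is a product at $x$ along the preimages of $E^u_g(\xi(x))$ and $E^s_g(\xi(x))$ under $D\xi(x)$.

We apply Proposition~\ref{prop:key} and, if necessary, replace $g$ by $g^{-1}$. This gives a set $Z$ of such points, with $\nu(Z)>0$ and hence $\nu'(Z)>0$, on which
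$$
D\xi(x)E^u_f(x)=E^u_g(\xi(x)),\qquad D\xi(x)E^s_f(x)=E^s_g(\xi(x)).
$$
By Theorem~\ref{thm:BLS}(c), $\mu_g|_Q$ is a product of two measures without atoms. Fubini's theorem then gives a local unstable manifold of $Q$ that contains uncountably many points of $\xi(Z)$. Let $y$ be one of them. Lemma~\ref{lem:tangent}, applied to $W=\xi^{-1}(W^u_g(y))$, shows that $\xi(W^u_f(x))=W^u_g(y)$ for some $x\in Z$. The same argument applies to stable manifolds. Taking closures and using Theorem~\ref{thm:BLS}(a), we get
\begin{equation}\label{eq:Jpm}
\xi(\J^-(f))=\J^-(g),\qquad \xi(\J^+(f))=\J^+(g).
\end{equation}

To see that $\xi$ is polynomial we compare Green functions, as in~\cite{CD1}. By~\eqref{eq:Jpm} and Theorem~\ref{thm:current}, $\xi^*T^+_g=cT^+_f$ for some $c>0$. So $G^+_g\circ\xi-cG_f^+$ is the real part of an entire function $F$ on $\C^2$, and it vanishes on $\J^+(f)$. For a regular point $x$ the entire function $F\circ\psi^s_x$ has zero real part, and is thus constant. By the density of $W^s_f(x)$, the function $F$ is constant on $\J^+(f)$. The current $T^+_f$ has a continuous potential, so its support is not contained in an analytic curve. Hence $F$ is constant and $G^+_g\circ\xi=cG^+_f$. Likewise $G^-_g\circ\xi=c'G^-_f$. By~\eqref{eq:growth}, $\xi$ has polynomial growth, so it is a polynomial automorphism.

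Now $\xi\circ f\circ\xi^{-1}$ and $g$ are loxodromic and have the same set $\J^+$, by~\eqref{eq:Jpm}. Theorem~\ref{thm:lamy} gives Equation~\eqref{eq:main}.
\qed

\subsection{Proof of Theorem~\ref{thm:main1}}
If $f^n=g^m$ with $n,m\neq0$, then $f$ and $g$ have the same sets $\J$, $\J^*$, and $\K$. Conversely, the equality of $\J$, $\J^*$, or $\K$ gives condition (1), (2), or (3) of Theorem~\ref{thm:main2}, respectively, with $\xi=\mathrm{id}$. Condition (5) then says that $f^n=g^m$.
\qed

\bigskip

Condition (3) is phrased in terms of filled Julia sets because Proposition~\ref{prop:ac} needs the zero sets of the two Green functions to agree, and Lemma~\ref{lem:hull} is a global statement. Our argument leaves the following open.

\begin{question}
Suppose that $\J^*(f)\cap U=\J^*(g)\cap U\neq\emptyset$ for an open set $U$. Is $f^n=g^m$ for some non-zero integers $n,m$?
\end{question}

\section{Other surfaces and weaker hypotheses}\label{sec:examples}
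\noindent The first example shows that Theorem~\ref{thm:main1} does not extend to all affine surfaces. The second shows that, in $\C^2$, two natural weakenings of our hypotheses are not enough.

\begin{ex}
Monomial maps. A matrix in $\mathrm{SL}_2(\Z)$ with rows $(a,b)$ and $(c,e)$, and with $a+e>2$, acts on $(\C\setminus\{0\})^2$ by
$$
(z,w)\mapsto(z^aw^b,\,z^cw^e).
$$
For every such matrix, the points with relatively compact orbits form the torus $|z|=|w|=1$, and the measure of maximal entropy is the Haar measure of this torus. Two matrices with different pairs of eigenlines have no common non-zero power. The unstable manifold of a point $(z,w)$ of the torus is parametrized by $\zeta\mapsto(ze^{is\zeta},we^{it\zeta})$, where $(s,t)$ is a real expanding eigenvector, and it meets the torus exactly for $\zeta\in\R$. So the slices are flat here, and it is Proposition~\ref{prop:slice} that fails.
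\end{ex}

\begin{ex}
Siegel balls. Let $\lambda_1,\lambda_2$ be a Diophantine pair of numbers of modulus 1, and let
$$
g(z,w)=(z^2+(\lambda_1+\lambda_2)z-\lambda_1\lambda_2w,\ z).
$$
The eigenvalues of $g$ at the fixed point $0$ are $\lambda_1,\lambda_2$. By Siegel's theorem $g$ is linearizable there, so $\K(g)$ contains a ball $B$ centered at $0$.

Any loxodromic automorphism is conjugate by a homothety to a map $f$ whose filled Julia set lies in $\frac12B$. Then $\K(f)$ is a proper subset of $\K(g)$, and no relation $f^n=g^m$ with $n,m\neq0$ holds. So an inclusion of filled Julia sets is not enough.

Next let $f$ be the conjugate of $g$ by a small non-zero translation. Then both filled Julia sets contain $\frac12B$. They are different, because no non-empty compact set is invariant under such a translation. So in condition (3) of Theorem~\ref{thm:main2} it is not enough that $U$ meets $\K(f)$.
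\end{ex}

\begin{thebibliography}{BLM}

\bibitem[Ab]{Ab} M.~Abboud, \emph{Rigidity of periodic points for loxodromic automorphisms of affine surfaces}, Preprint, 2024.

\bibitem[BK]{BK} E.~Bedford, K.~Kim, \emph{No smooth Julia sets for polynomial diffeomorphisms of $\C^2$ with positive entropy}, J.\ Geom.\ Anal.\ 27 (2017), 3085--3098.

\bibitem[BLS]{BLS} E.~Bedford, M.~Lyubich, J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy and laminar currents}, Invent.\ Math.\ 112 (1993), 77--125.

\bibitem[BS1]{BS1} E.~Bedford, J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent.\ Math.\ 103 (1991), 69--99.

\bibitem[BS2]{BS2} E.~Bedford, J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. III: Ergodicity, exponents and entropy of the equilibrium measure}, Math.\ Ann.\ 294 (1992), 395--420.

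\bibitem[BT1]{BT1} E.~Bedford, B.~A.~Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math.\ 149 (1982), 1--40.

\bibitem[BT2]{BT2} E.~Bedford, B.~A.~Taylor, \emph{Fine topology, \v Silov boundary, and $(dd^c)^n$}, J.\ Funct.\ Anal.\ 72 (1987), 225--251.

\bibitem[BLM]{BLM} M.~Bonk, M.~Lyubich, S.~Merenkov, \emph{Quasisymmetries of Sierpi\'nski carpet Julia sets}, Adv.\ Math.\ 301 (2016), 383--422.

\bibitem[CD1]{CD1} S.~Cantat, R.~Dujardin, \emph{Holomorphically conjugate polynomial automorphisms of $\C^2$ are polynomially conjugate}, Bull.\ Lond.\ Math.\ Soc.\ 56 (2024).

\bibitem[CD2]{CD2} S.~Cantat, R.~Dujardin, \emph{Some rigidity results for polynomial automorphisms of $\C^2$}, Preprint, 2024.

\bibitem[DS]{DS} T.-C.~Dinh, N.~Sibony, \emph{Rigidity of Julia sets for H\'enon type maps}, J.\ Mod.\ Dyn.\ 8 (2014), 499--548.

\bibitem[Du]{Du} R.~Dujardin, \emph{Polynomial automorphisms of $\C^2$ with the same equilibrium measure}, Preprint, arXiv:2610.37600.

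\bibitem[DF]{DF} R.~Dujardin, C.~Favre, \emph{The dynamical Manin--Mumford problem for plane polynomial automorphisms}, J.\ Eur.\ Math.\ Soc.\ 19 (2017), 3421--3465.

\bibitem[FGH]{FGH} S.~Fenner, F.~Green, S.~Homer, \emph{Fixed-parameter extrapolation and aperiodic order}, Preprint.

\bibitem[FS]{FS} J.~E.~Forn\ae ss, N.~Sibony, \emph{Complex dynamics in higher dimensions}, in: Complex potential theory (Montreal, 1993), Kluwer, Dordrecht, 1994, 131--186.

\bibitem[FM]{FM} S.~Friedland, J.~Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam.\ Systems 9 (1989), 67--99.

\bibitem[Ha]{Ha} R.~Harvey, \emph{Removable singularities for positive currents}, Amer.\ J.\ Math.\ 96 (1974), 67--78.

\bibitem[HO]{HO} J.~H.~Hubbard, R.~W.~Oberste-Vorth, \emph{H\'enon mappings in the complex domain I: The global topology of dynamical space}, Publ.\ Math.\ IH\'ES 79 (1994), 5--46.

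\bibitem[JX]{JX} Z.~Ji, J.~Xie, \emph{Local rigidity of Julia sets}, arXiv:2302.02562.

\bibitem[La]{La} S.~Lamy, \emph{L'alternative de Tits pour $\mathrm{Aut}[\C^2]$}, J.\ Algebra 239 (2001), 413--437.

\bibitem[Le]{Le} N.~Levenberg, \emph{Monge--Amp\`ere measures associated to extremal plurisubharmonic functions in $\C^n$}, Trans.\ Amer.\ Math.\ Soc.\ 289 (1985), 333--343.

\bibitem[LP]{LP} G.~Levin, F.~Przytycki, \emph{When do two rational functions have the same Julia set?} Proc.\ Amer.\ Math.\ Soc.\ 125 (1997), 2179--2190.

\bibitem[Ma]{Ma} P.~Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ.\ Press, Cambridge, 1995.

\bibitem[MS]{MS} S.~Merenkov, L.~Shen, \emph{Quasiregular maps of Sierpi\'nski carpet Julia sets}, Preprint, arXiv:2601.18109.

\bibitem[Pi]{Pi} R.~G.~E.~Pinch, \emph{$a$-convexity}, Math.\ Proc.\ Cambridge Philos.\ Soc.\ 97 (1985), 63--68.

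\bibitem[Vi]{Vi} G.~Vigny, \emph{Rigidity of the Julia set for H\'enon--Sibony maps}, Preprint, arXiv:2605.20935.

\end{thebibliography}
\end{document}
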